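\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,url,hyperref}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\ep}{\epsilon}
\newcommand{\val}{\mathsf{Val}}
\newcommand{\appeal}{\mathsf{Appeal}}
\newcommand{\off}{\mathsf{off}}
\newcommand{\coin}{\mathsf{coin}}
\newcommand{\chain}{\mathsf{chain}}
\newcommand{\sel}{\mathsf{sel}}
\newcommand{\pos}{\mathsf{pos}}
\newcommand{\cut}{\mathsf{cut}}

\title{Howard's Policy Iteration Has Exponential Smoothed Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a $2^{\Omega(N)}$ lower bound on the smoothed complexity of Howard's Policy Iteration for Markov Decision Processes with $N$ states. Our MDPs have at most two actions per state, and every probabilistic action is a fair coin toss. For any fixed $\sigma<1/2$, the bound holds under \emph{every} perturbation of the rewards and the nonzero transition probabilities by at most $\sigma$. It applies to the reachability, total reward and average reward criteria, and to discount factors exponentially close to $1$. The bound is optimal up to the constant in the exponent. Christ and Yannakakis had shown a bound of $2^{\Omega(N^{1/3})}$ for perturbations of size $1/N$, and had left constant perturbations, reachability and discounting open.
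\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{Markov Decision Process (MDP)} describes a system that moves at random among finitely many states, under the influence of a controller who picks an action at every step \cite{Howard,Puterman}. The controller may wish to maximize the total, average or discounted reward, or the probability of reaching a target. A standard way to find an optimal policy is Howard's \emph{Policy Iteration} (PI), also called \emph{Greedy PI}. It evaluates the current policy, moves every state to its best action with respect to these values, and repeats.

For a discount factor $\gamma$, the number of iterations is polynomial in the size of the MDP and in $1/(1-\gamma)$ \cite{Ye,HMZ,Scherrer}. In general it can be exponential. Building on work of Friedmann for parity games \cite{Friedmann}, Fearnley \cite{Fearnley} proved this for the total and average reward criteria, and Hollanders, Delvenne and Jungers \cite{HDJ} transferred the bound to discounted MDPs. Recently Zhong and Ye \cite{ZY} obtained $2^{\Omega(N)}$ iterations on deterministic MDPs with $N$ states and a constant number of actions per state, using rewards with $O(N)$ bits. With rewards of constant bit length, their bound for the discounted criterion is $2^{\Omega((N/\log N)^{1/4})}$. All of these are worst-case results.

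\emph{Smoothed analysis}, introduced by Spielman and Teng \cite{ST}, asks whether hard instances stay hard when their numerical data are perturbed. Christ and Yannakakis \cite{CY} studied this question for PI, in a model that perturbs rewards and probabilities but keeps the transition graph. They constructed MDPs on which Greedy PI needs $2^{\Omega(N^{1/3})}$ iterations, under the total and average reward criteria, for every perturbation of size at most $1/N$. For reachability they proved an exponential bound without perturbations. They asked whether perturbations of constant size make the expected running time polynomial, and whether their smoothed bound extends to reachability and to discounting. Later work has given polynomial smoothed bounds for other variants of policy iteration on \emph{deterministic} games \cite{LS24,LS26,ACL}. We know of no earlier improvement of the lower bound of \cite{CY}.

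\subsection{Our Results}

We show that Greedy PI stays exponential under perturbations of constant size. Our instances are \emph{coin MDPs}: every state other than a sink either has two deterministic actions or tosses a coin.

Fix any $\sigma<1/2$. Our main result (Theorem~\ref{thm:reach}) gives a reachability MDP with $N$ states and fair coins, together with an initial policy, such that Greedy PI takes $2^{\Omega(N)}$ iterations however the individual coins are biased within $[\frac12-\sigma,\frac12+\sigma]$. This is the whole range in which perturbations are sure to preserve the graph: at radius $1/2$, every probabilistic action of every MDP has a transition that can be deleted. Even without perturbations, we are not aware of an earlier $2^{\Omega(N)}$ bound in which all the numerical data have constant bit length.

The same bound holds for the total and average reward criteria, and a bound of $\min\{2^N,1/(1-\gamma)\}^{\Omega(1)}$ holds for the discounted criterion (Theorem~\ref{thm:rewards}). Here the unperturbed rewards are $0$ and $1$, and we let the zero rewards be perturbed too. Thus constant perturbations do not give polynomial time, and both extensions asked about in \cite{CY} hold. Because the exponent is linear, the expected number of iterations is exponential also under Gaussian noise of small constant variance (Corollary~\ref{cor:random}).

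The order of the exponent is optimal, since a coin MDP has at most $2^N$ policies. More actions do not help: if an MDP has polynomially many actions and every policy reaches a sink, then for any constant $\sigma>0$ some perturbation of radius $\sigma$ is solved in $2^{O(N)}$ iterations (Theorem~\ref{thm:upper}). That theorem also shows that the constant in our exponent has to tend to $0$ as $\sigma\to1/2$. The constant that our proof gives is very small, and we do not try to optimize it.

\subsection{Outline of proof techniques}

An exponentially small probability can be produced by a long chain of coins \cite{MC,CY}. There are two obstacles to using such chains here. Each chain costs linearly many states, so a linear exponent allows only a constant number of them. Moreover, a constant perturbation changes the probability of a chain by an exponential factor, so two different chains cannot be calibrated against each other in advance.

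We therefore do not simulate a binary counter, and the sequence of policies in our proof depends on the perturbation. The MDP consists of two \emph{registers}, each with three long chains. A register can store a word of $n=\Theta(N)$ bits and convert it into a value. The conversion is unknown to us, but it is monotone and has exponentially fine resolution. The registers take turns. While one of them holds a value $x$, the other \emph{measures} $x$ on its own scale, finds a word whose value is slightly larger, and takes over. After an initial transient, each turn gains an exponentially small amount, so there are exponentially many turns.

A stored word has to be protected from Greedy PI, and protecting it for $T$ iterations costs us $\Theta(T)$ states per bit. Hence a turn may last only a constant number of iterations, which rules out binary search. We use a search that starts from the register's previous word and makes $n$ comparisons in parallel. A Boolean circuit, simulated by Greedy PI itself, carries it out. The circuit tolerates large perturbations because its signals are qualitative: a wire carries $0$ if a walk from it surely returns to a certain state, and $1$ if the walk may go astray.

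Several ingredients have precedents. Delaying PI by a line of states, and closing a cycle that has a tiny exit probability, go back to \cite{Friedmann,Fearnley}. Clock-driven simulation of circuits by policy iteration is due to Fearnley and Savani \cite{FS15,FS18}. Two cycles that hand a stored word back and forth also appear in \cite{ZY}. The main new ingredients are the measurement, which replaces the calibration of parameters, and gates that work for arbitrary bounded biases while sharing a constant number of long chains.

\medskip
\noindent{\bf Organization of the paper.}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:reach} contains the construction and the bound for reachability. Section~\ref{sec:rewards} derives the bounds for the reward criteria, and Section~\ref{sec:upper} proves the matching upper bound.

\section{Preliminaries}\label{sec:prelim}

An MDP has a finite set of states, also called nodes. Some states are sinks. Every other state $s$ has a finite set of actions, and action $a$ has a reward $r(s,a)$ and transition probabilities $p(s'\mid s,a)$. A \emph{policy} $\pi$ selects one action at each non-sink state, and so defines a random walk. The MDP is \emph{stopping} if, under every policy, every state has a path to a sink.

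Under the \emph{total reward} criterion, the value $\val^\pi(s)$ in a stopping MDP is the expected sum of the rewards on the walk from $s$. The appeal of an action is
\[
\appeal^\pi(s,a)=r(s,a)+\sum_{s'}p(s'\mid s,a)\,\val^\pi(s').
\]
Under the \emph{reachability} criterion there are no rewards, and there are two sinks $0^*$ and $1^*$ of values $0$ and $1$. The value of $s$ is then the probability of reaching $1^*$. For the \emph{discounted} and \emph{average reward} criteria we use a single sink with a self-loop. In the discounted case, the reward of step $j\ge0$ is multiplied by $\gamma^j$, and the sum in the appeal by $\gamma$. In the average reward case, if the MDP is stopping and the loop has reward $0$, all gains vanish and PI compares biases, which are the total reward values \cite{Fearnley,Puterman}.

In one iteration, \emph{Greedy PI} replaces the action at every state by one of greatest appeal, keeping the current action if it is among the best. It stops when nothing changes, and the policy is then optimal.

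In a \emph{coin MDP}, each non-sink state is either a \emph{decision node}, with two deterministic actions, or a \emph{coin}, with one action that has two outcomes. The MDP is \emph{fair} if all these outcomes have probability $1/2$, and \emph{$\eta$-bounded} if they all have probability at least $\eta$. We often use the following fact, which follows by considering a simple path: in an $\eta$-bounded coin MDP with $N$ states, the probability of reaching one set of states before another is either $0$ or at least $\eta^N$. Under a given policy, a node \emph{points at} $X$ if selected deterministic actions lead from it to $X$.

\paragraph{Smoothed model.}
We use the model of \cite{CY}. An MDP is \emph{within perturbation radius $\sigma$} of $M$ if it arises from $M$ by changing each reward and each nonzero probability by at most $\sigma$, so that the probabilities of each action still form a distribution. We let zero rewards change as well, which \cite{CY} does not. Under the reachability criterion only probabilities change. The initial policy is fixed before the perturbation is chosen. A lower bound for all MDPs within radius $\sigma$ implies the same bound on the expectation under any distribution on them.

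\paragraph{Approximate runs.}
To treat all criteria at once, we let near-ties be resolved arbitrarily.

\begin{defin}
A \emph{$\tau$-run} of a coin MDP under the reachability criterion is an infinite sequence of policies $\pi_0,\pi_1,\dots$ with the following property. If under $\pi_\nu$ the appeal of one action of a decision node exceeds that of the other by more than $\tau$, then $\pi_{\nu+1}$ selects the better action.
\end{defin}

We call $\nu$ the \emph{time}. The policies of Greedy PI, with the last one repeated forever, form a $\tau$-run for every $\tau\ge0$. We write $X\prec Y$ if $\val(X)+\tau<\val(Y)$ at the current time.

\section{A smoothed lower bound for Greedy PI under the reachability criterion}\label{sec:reach}

Fix $0<\eta\le1/100$ and an integer $b\ge2$ with $(1-\eta)^b\le\eta$. Constants in this section may depend on $\eta$. For every large integer $k$ we construct a graph with $N=\Theta(k)$ states. Its coins have arbitrary probabilities in $[\eta,1-\eta]$, which stay fixed throughout the analysis.

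\subsection{Building blocks}

\paragraph{Chains.}
We write $\coin(X,Y)$ for a new coin with successors $X$ and $Y$, and put
\[
\chain_0(X,Y)=X,\qquad \chain_j(X,Y)=\coin(\chain_{j-1}(X,Y),Y).
\]
A walk from $\chain_j(X,Y)$ leaves the chain at $X$ with some probability $P_j$, and otherwise at $Y$. Along one chain,
\begin{equation}\label{eq:chain}
\eta^j\le P_j\le\eta^{j/b},\qquad P_j-P_{j+1}\ge\eta P_j .
\end{equation}

\paragraph{Lanes.}
A \emph{lane} of length $J$, with \emph{source} $X_0$ and \emph{exits} $X_1,\dots,X_J$, consists of decision nodes $z_1,\dots,z_J$. Node $z_j$ chooses between $z_{j-1}$ and $X_j$, where $z_0=X_0$. The lane is at \emph{stage} $i\in\{0,\dots,J\}$ if $z_1,\dots,z_i$ select their predecessors and the other nodes select their exits. Its \emph{end} $z_J$ points at $X_0$ at stage $J$, and at $X_J$ at the other stages.

\begin{lemma}\label{lem:lane}
Suppose that a lane is at stage $i$ at some time of a $\tau$-run.
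\begin{enumerate}[(a)]
\item If $X_1\prec\dots\prec X_J\prec X_0$, its next stage is $\min(i+1,J)$. We say that it \emph{advances}.
\item If $X_0\prec X_1\prec\dots\prec X_J$, its next stage is $0$.
\item If $i=J$ and $X_0\prec X_j$ for all $j\ge1$, its next stage is $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Node $z_j$ compares $X_j$ with $z_{j-1}$. The latter has the value of $X_0$ if $j\le i+1$, and the value of $X_{j-1}$ otherwise.
\end{proof}

\paragraph{A search with a constant number of queries.}
Let $0<\beta\le1/2$. A \emph{$\beta$-splitting} of depth $n$ assigns a closed interval $I_w$ to every binary word $w$ of length at most $n$. The empty word gets $[0,1]$. For $|w|<n$, a point $\cut(w)$ divides $I_w$ into a left part $I_{w0}$ and a right part $I_{w1}$, each of length at least $\beta|I_w|$. Words of length $n$ are \emph{leaves}.

Let $0\le y^-\le y^+\le 1$. A \emph{query} at a leaf $c$ returns any bits $a_1,\dots,a_n$ such that
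\begin{equation}\label{eq:answers}
a_i=1\ \Longrightarrow\ \cut(c_1\cdots c_{i-1})\le y^+,\qquad
a_i=0\ \Longrightarrow\ \cut(c_1\cdots c_{i-1})\ge y^- .
\end{equation}
The search keeps a leaf $c$ and a prefix $w$ of $c$. Initially $c$ is given and $w$ is empty. In one step it queries $c$. If $a_i=c_i$ for all $i>|w|$, it sets $w=c$. Otherwise it takes the least $i>|w|$ with $a_i\ne c_i$, sets $w=c_1\cdots c_{i-1}a_i$, and then sets $c=w0\cdots0$. After $K$ steps it returns the leaf $w1\cdots1$. Here $K$ is the least integer with $(1-\beta)^{K-2}\le\beta/2$.

\begin{lemma}\label{lem:search}
Let $y_0$ and $y_1$ be the right endpoints of the intervals of the initial leaf and of the returned leaf. If $y_0<y^-$, then
\[
y^-\le y_1\le y^++\tfrac12(y^+-y_0)+(1-\beta)^n .
\]
\end{lemma}

\begin{proof}
Call a word \emph{valid} if its interval meets $[y^-,y^+]$. By \eqref{eq:answers}, if $c_1\cdots c_{i-1}$ is valid, then so is $c_1\cdots c_{i-1}a_i$. Hence $w$ is always valid. At the end $y_1=\max I_w$, so $y^-\le y_1\le y^++|I_w|$. If the final $w$ is a leaf, then $|I_w|\le(1-\beta)^n$ and we are done. Assume that it is not. Then every step finds a disagreement and lengthens $w$.

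In the first step, $c_i=1$ implies $\cut(c_1\cdots c_{i-1})\le y_0<y^-$, and so $a_i=1$. The disagreement therefore has $c_i=0$ and $a_i=1$. Thus the resulting word $w$ has $\min I_w=\cut(c_1\cdots c_{i-1})\ge y_0$.

The second step replaces $w$ by some $w0^j1$ with $\cut(w0^j)\le y^+$. Since $I_{w0^j}$ and $I_w$ have the same left endpoint, $\beta|I_{w0^j}|\le y^+-y_0$. Each of the remaining $K-2$ steps multiplies the length by at most $1-\beta$. The final length is at most $(y^+-y_0)/2$.
\end{proof}

To express a step as a circuit, let $\chi_i$ be the truth value of $i\le|w|$. Then
\begin{equation}\label{eq:circuit}
d_i=\neg\chi_i\wedge(a_i\oplus c_i),\qquad
\chi_i^{\rm new}=\neg\bigvee_{j<i}d_j,\qquad
c_i^{\rm new}=\chi_i^{\rm new}\wedge(c_i\oplus d_i).
\end{equation}
The returned leaf has bits $c_i\vee\neg\chi_i$.

\subsection{Full construction}\label{sec:construction}

Put
\[
\ell=4b,\qquad \beta=\eta^{b\ell+\ell+2},\qquad T=12K+10,\qquad n=\lceil\beta^{-1}\ln(1/\eta)\rceil\,(10b^5+1)\,k ,
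\]
where $K$ is defined from $\beta$ as above. Of these, only $n$ depends on $k$.

Besides the sinks, the MDP contains two \emph{floors} $F_0=\chain_b(1^*,0^*)$ and $F_1=\coin(F_0,0^*)$. Their values $f_0,f_1$ satisfy
\begin{equation}\label{eq:floors}
f_1\ge\eta^{b+1},\qquad f_0-f_1\ge\eta^{b+1},\qquad f_0\le\eta .
\end{equation}
The rest of the MDP consists of two registers $R_0,R_1$ of the same shape, where $R_i$ uses the floor $F_i$. We describe one register, with floor $F$ of value $f$. Primes refer to the other register. The central node of a register is its \emph{hub} $h$, whose two actions are given below.

\paragraph{Long chains.}
Let $G=\chain_{9b^4k}(1^*,h)$ and $B=\chain_{10b^5k}(F,h)$. On one further chain we name the nodes
\[
\mu_j=\chain_{5b^2k+j}(0^*,h)\quad(1\le j\le2T),\qquad
\lambda_j=\chain_{7b^3k+j}(0^*,h)\quad(1\le j\le T-1).
\]

\paragraph{Timers and clocks.}
For $1\le s\le T-1$, \emph{timer $s$} is a lane of length $J_s=T+s-3$ with source $\lambda'_s$ and exits $\mu_1,\dots,\mu_{J_s}$. These sources are the only links between the registers.

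For a set $S\subseteq\{1,\dots,T-1\}$ with elements $s(1)<\dots<s(q)$, put $e_{S,0}=\mu_{2T}$. Let $e_{S,i}$ be a decision node that chooses between $e_{S,i-1}$ and the end of timer $s(i)$. The \emph{clock} of $S$ is $e_S=e_{S,q}$. We build clocks for
\[
S_0=\{1,\dots,T-1\},\qquad S^*=\{s_1,\dots,s_K,\,T-3\}\ \text{ with } s_j=12j-7,
\]
and for the singletons $\{2\},\dots,\{T-3\}$. All these sets except $S_0$ are called \emph{schedules}. No schedule contains two consecutive integers.

\paragraph{Gates, sensors and wires.}
A \emph{gate} has a schedule $S$, a duration $J$ and an input node $W$. Its \emph{trigger} is $\omega=\coin(e_S,\coin(G,W))$. The gate is a lane of length $J$ with source $h$ and exits $X_j=\chain_{j-1}(\omega,h)$, all on one chain. It is \emph{idle} at stage $J$ and \emph{active} at the other stages.

A \emph{sensor} for a node $X$, with schedule $\{s\}$, is a decision node. It is idle if it selects $h$, and active if it selects its other successor $\coin(e_{\{s\}},X)$.

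A \emph{wire} is the hub, the end of a gate, a sensor, or a coin whose successors are two previously formed wires. Each wire thus \emph{collects} a set of gates and sensors, the hub collecting the empty set. A wire is \emph{clean} if everything it collects is idle, and \emph{dirty} otherwise. The input of every gate will be a wire.

\paragraph{Selectors and the ladder.}
A \emph{selector} $\sel(X_0,X_1)$ is a decision node whose action $a\in\{0,1\}$ leads to $\chain_\ell(X_a,Z_a)$. The \emph{blocker} $Z_a$ is a single coin that collects two gates belonging to this action:
\begin{itemize}
\item a \emph{write gate}, with schedule $S^*$ and duration $1$;
\item a \emph{hold gate}, with schedule $\{T-3\}$ and duration $T+5$.
\end{itemize}
The two gates have the same input, the \emph{command wire} of the action.

The \emph{ladder} starts with $l_0=B$ and $u_0=\chain_{bk}(\sel(h,G),G)$. We call $\sel(h,G)$ the \emph{margin selector}. For $1\le i\le n$, let
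\[
m_i=\chain_{b\ell}(\coin(l_{i-1},u_{i-1}),h),\qquad
l_i=\sel(l_{i-1},m_i),\qquad u_i=\sel(m_i,u_{i-1}).
\]

\paragraph{The hub.}
The \emph{guard} is a wire that collects $T-4$ gates, of duration $1$ and input $h$, with the schedules $\{2\},\dots,\{T-3\}$. Let $C=\coin(u_n,\text{guard})$. The hub chooses between $C$, in which case it is \emph{closed}, and $e_{S_0}$, in which case it \emph{follows}.

\paragraph{The controller.}
It remains to drive the command wires. At time $\nu$, the \emph{local time} of $R_1$ is $\nu\bmod2T$, and that of $R_0$ is $(\nu+T)\bmod 2T$. Proposition~\ref{prop:gates} will show that a gate with schedule $S$ \emph{fires} at local time $t$ exactly when $t\in S$ and its input is clean. It is then active at the local times $t+1,\dots,t+J$, and otherwise it is idle. So a gate computes the NOR of what its input collects. We design the controller for this behavior. All its gates have singleton schedules, and duration $1$ unless stated otherwise.

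Say that a bit is \emph{available} at local time $t$ if there are two gates such that, at that time, the first is active exactly if the bit is $1$ and the second exactly if it is $0$. We use three operations, each costing $O(1)$ gates.
\begin{enumerate}[(i)]
\item An available bit stays available one step longer if we negate both of its gates.
\item Any function of at most three available bits can be made available two steps later. The first step computes all minterms, as NORs of literals. The second computes the NOR of the rejecting minterms and the NOR of the accepting ones.
\item The bit that says whether a wire is dirty at local time $t$ can be made available at $t+2$. A gate of duration $2$ carries its negation at $t+1$ and $t+2$, and a gate with schedule $\{t+1\}$ negates that gate.
\end{enumerate}
The command wire of each action collects one \emph{command gate} with schedule $\{s-1\}$ for every $s\in S^*$. A \emph{configuration} is a pair $(c,\alpha)\in\{0,1\}^n\times\{0,1\}$. It prescribes action $c_i$ at $l_i$ and $u_i$, and action $\alpha$ at the margin selector. To \emph{command} it at local time $s$ means that exactly the prescribed actions have dirty command wires at that time. If its bits are available at $s-1$, the command gates achieve this as in (i).

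The controller runs the search of Lemma~\ref{lem:search}. At local time $2$ it reads bit $c_i$ of the initial leaf from the two hold gates of $u_i$: the gate of action $0$ stands for $c_i=1$, and that of action $1$ for $c_i=0$. By (i) and (ii), the leaf $c$ and the constant bits $\chi_i=0$ are available at $s_1-1=4$. Step $j$ of the search starts with $c$ and $\chi$ available at $s_j-1$. Carrying bits and constants along by (i), it proceeds as follows.
\begin{itemize}
\item At $s_j$, the configuration $(c,0)$ is commanded.
\item For each $i$ there is a sensor for $m_i$ with schedule $\{s_j+2\}$. The answer $a_i$ is $1$ if this sensor is idle at $s_j+3$, and $0$ otherwise. By (iii) it is available at $s_j+5$.
\item The bits $d_i$, $\chi_i^{\rm new}$ and $c_i^{\rm new}$ of \eqref{eq:circuit} are made available at $s_j+7$, $s_j+9$ and $s_j+11$, by (ii), (iii) and (ii) respectively.
\end{itemize}
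For $\chi^{\rm new}$ we need wires that collect all prefixes of a list of $n$ gates. We pair up neighbors, recurse on the pairs, and add one coin for each remaining prefix. This takes $O(n)$ coins and has depth $O(\log n)$, as in \cite{BK}. The returned leaf $\hat c$ is available at $s_K+13=T-4$, and $(\hat c,1)$ is commanded at $T-3$. This completes the construction.

\begin{lemma}\label{lem:size}
The MDP is stopping, it has $N=\Theta(k)$ states, and its wires have depth $O(\log k)$.
\end{lemma}

\begin{proof}
Since $K$, $T$, $b$ and $\ell$ are constants, a register has $O(n)$ gates, sensors and selectors, each of constant size, and $O(n)$ further nodes. Apart from the prefix wires, every wire collects $O(1)$ gates or sensors.

Fix a policy. The floors and long chains have paths to a sink, and hence so do the timers and clocks. Every coin in the chain of $u_0$ has the successor $G$. By induction on $i$, the nodes $m_i,l_i,u_i$ have paths to a sink, and so do $C$ and $h$. Every node of a gate, sensor or wire has a path to $h$ or to a clock. Each remaining node has a path to one of the nodes already treated.
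\end{proof}

\paragraph{Scales.}
We use the quantities
\[
\Delta=\eta^{4bk},\qquad \zeta=\eta^{5bk},\qquad \kappa=\eta^{8b^3k},\qquad \xi=\eta^{2k}\kappa,\qquad \ep=\eta^{9b^3k},\qquad \tau=\eta^{2N}.
\]
Since $N>10b^5k$, each term of the sequence
\[
\eta^k,\ \Delta,\ \zeta,\ \kappa,\ \xi,\ \ep,\ \eta^N,\ \tau
\]
is at most $\eta^k$ times the one before. All inequalities below are for $k$ sufficiently large in terms of $\eta$.

We write $v=\val(h)$, and call $\off(X)=\val(X)-v$ the \emph{offset} of a node $X$ of the register. By \eqref{eq:chain}, the offsets of $G$ and $B$ lie in $[-\ep,\ep]$.

\subsection{The values stored by a register}

The ladder is \emph{set to} $(c,\alpha)$ if every selector takes the prescribed action and the blockers of these actions are clean. A walk that enters a clean wire goes to $h$. So a walk from $l_i$, $u_i$ or $m_i$ in a set ladder moves down the ladder until it reaches $l_0$ or $u_0$, or is sent to $h$. The \emph{weight} of such a node $X$ is the probability of reaching $\{l_0,u_0\}$ before $h$. Its \emph{position} $\pos(X)$ is the probability, conditioned on this event, that the node reached is $u_0$. The positions of $l_i,u_i,m_{i+1}$ depend only on the prefix $w=c_1\cdots c_i$. Define
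\[
I_w=[\pos(l_i),\pos(u_i)],\qquad \cut(w)=\pos(m_{i+1}).
\]

\begin{lemma}\label{lem:split}
These intervals form a $\beta$-splitting.
\end{lemma}

\begin{proof}
Returning to $h$ with some probability changes weights but not positions. Hence $I_w$ is divided at $\cut(w)$ into $I_{w0}$ and $I_{w1}$. Let $Q=\eta^{-(b\ell+\ell+1)}$. We claim that the ratio of the weights of $l_i$ and $u_i$ lies in $[1/Q,Q]$. For $i=0$ it is $1$.

Of the two selectors at level $i$, one keeps an endpoint from level $i-1$, say of weight $W_1$, and the other takes $m_i$. Let $W_2$ be the weight of the discarded endpoint. By \eqref{eq:chain}, the new weights are $q_1W_1$ and $q_2(pW_1+(1-p)W_2)$, where
\[
\eta^\ell\le q_1\le1,\qquad \eta^{b\ell+\ell}\le q_2\le\eta^\ell,\qquad \eta\le p\le1-\eta .
\]
The ratio of the second weight to the first is at least $q_2p\ge1/Q$ and at most $p+(1-p)Q\le Q$. This proves the claim. Finally, $\pos(m_i)$ is the average of the two endpoint positions with coefficients proportional to $pW_1$ and $(1-p)W_2$. After normalization each coefficient is at least $\eta/Q=\beta$.
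\end{proof}

\begin{lemma}\label{lem:phi}
For each register there are increasing continuous bijections $\phi_0,\phi_1:[0,1]\to[f,1]$ with the following properties.
\begin{enumerate}[(a)]
\item If the ladder is set to $(c,\alpha)$ and $X\in\{m_1,\dots,m_n,u_n\}$, then $\off(X)=\rho\,(\phi_\alpha(\pos(X))-v)$ for some $\rho\ge\eta^N$.
\item $\phi_0$ is concave and differentiable, and its derivative is at most $\eta^k(1-\beta)^{-n}$.
\item $0\le\phi_1(y)-\phi_0(y)\le\eta^k$ for all $y$. If $\phi_0(y)\le1/2$, then $\phi_1(y)-\phi_0(y)\ge\frac14\eta^{bk+\ell}(\phi_0(y)-f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_\alpha$ be the probability of reaching $1^*$ before $h$ from $u_0$ when the ladder is set to $(c,\alpha)$. Let $q$ be the probability of reaching $F$ before $h$ from $B$. The chain of $u_0$ leads to the margin selector with a probability $P\in[\eta^{bk},\eta^k]$, and action $1$ of that selector leads to $G$ with a probability $\tilde P\in[\eta^\ell,\eta^4]$. Therefore
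\[
g_1=(1+\delta)g_0,\qquad \delta=\frac{P\tilde P}{1-P}\in[\eta^{bk+\ell},\eta^k],\qquad
\eta^{10b^5k}\le q\le\eta^{10b^4k}\le\tfrac12\eta^{9b^4k}\le g_0 .
\]
Define
\[
\psi_\alpha(y)=\frac{yg_\alpha}{yg_\alpha+(1-y)q},\qquad \phi_\alpha=f+(1-f)\psi_\alpha .
\]
A node of weight $W$ and position $y$ has offset $W\big(yg_\alpha(1-v)+(1-y)q(f-v)\big)$. This equals $\rho(\phi_\alpha(y)-v)$, where $\rho=W(yg_\alpha+(1-y)q)$ is the probability of reaching $\{1^*,F\}$ before $h$. It is positive, hence at least $\eta^N$. This proves (a).

The derivative of $\psi_0$ is $g_0q/(yg_0+(1-y)q)^2$. It is nonincreasing and at most $1/q$. Since $(1-\beta)^n\le\eta^{(10b^5+1)k}\le\eta^kq$, part (b) follows. For (c), use $\psi_0\le\phi_0$ and the identity
\[
\phi_1-\phi_0=\frac{\delta\,(\phi_0-f)(1-\psi_0)}{1+\delta\psi_0}. \qedhere
\]
\end{proof}

The \emph{output} of a leaf $c$ is $\phi_1(\max I_c)$. If the ladder is set to $(c,1)$, the output of $c$ is $x$, and the guard is clean, then Lemma~\ref{lem:phi}(a) gives
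\begin{equation}\label{eq:close}
\off(C)=\rho\,(x-v)\quad\text{for some }\rho\ge\eta^{N+1}.
\end{equation}
If moreover the hub is closed, then $\off(C)=0$, and so $v=x$.

\subsection{Invariant and phases}

\emph{Round $r$} consists of the times $rT,\dots,rT+T-1$. In this round $R_{r\bmod2}$ is the \emph{leader}, with local times $T,\dots,2T-1$. The other register is the \emph{follower}, with local times $0,\dots,T-1$. A \emph{holding period} of a register is a stretch of consecutive local times $T-1,T,\dots,2T-1,0,1,2$. At time $0$, both registers are partway through a holding period.

\paragraph{Invariant.}
The following conditions hold for each register, where $t$ is its local time.
\begin{enumerate}[label=(I\arabic*)]
\item Timer $s$ is at stage $\min(J_s,T+t-2)$ if $t\le T$, and at stage $\max(0,t-T-2)$ if $t>T$.
\item If $t\le T$, the node $e_{S,i}$ selects its timer exactly if $s(i)\le t$. If $t>T$, it selects $e_{S,i-1}$ whenever $i\le t-T$.
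\item A gate with schedule $S$ and duration $J$ is idle, or is at a stage $i<J$ with $(t-1-i)\bmod2T\in S$. A sensor with schedule $\{s\}$ is idle unless $t=s+1$.
\item The hub follows if $2\le t\le T-1$, and is closed otherwise.
\item During a holding period, the ladder is set to a configuration $(c,1)$ that stays the same throughout the period, and the hold gates of all unselected actions are active.
\end{enumerate}
Let $x_{-1}$ and $x_0$ be the outputs of the leaves held at time $0$ by $R_1$ and $R_0$. For $r\ge1$, let $x_r$ be the output for the holding period that begins at time $rT-1$. The last condition is:
\begin{enumerate}[label=(I\arabic*),start=6]
\item Every $x_r$ with $r\ge0$ that has been defined so far satisfies
$\Delta\le x_r-x_{r-1}\le2^{1-r}\eta+6\eta^k$. If $r\ge1$, then also $x_r\ge f_0+\eta^{2bk}$.
\end{enumerate}

\paragraph{Phases.}
While the leader keeps its value $x_r$, the follower goes through three phases.
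\begin{enumerate}
\item At local times $0$ and $1$ it is still closed, with value $x_{r-1}$.
\item At local times $2,\dots,T-1$ its hub climbs through the values of $\lambda'_2,\dots,\lambda'_{T-1}$, just below $x_r$. A clock is level with the hub at the times in its schedule and lags behind at other times. This drives the gates, which run the search.
\item At local time $T-1$ the new leaf is in place and the guard is clean. The hub then closes, with the value $x_{r+1}$.
\end{enumerate}

\paragraph{Initial policy.}
In $\pi_0$, the timers and clocks are as prescribed by (I1) and (I2), and both hubs are closed. All selectors take the actions of the configuration $(0^n,1)$. The hold gates of the unselected actions are at stage $2$ in $R_0$ and at stage $T+2$ in $R_1$. All other gates and all sensors are idle. This policy does not depend on the probabilities of the coins.

The policy $\pi_0$ satisfies (I1)--(I5). Since $\max I_{0^n}\le(1-\beta)^n$, Lemma~\ref{lem:phi} gives $f_0\le x_0\le f_0+2\eta^k$ and $f_1\le x_{-1}\le f_1+2\eta^k$. By \eqref{eq:floors}, it satisfies (I6) too. We only consider times up to $2^kT$, so summing the increments in (I6) gives
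\begin{equation}\label{eq:range}
\eta^{b+1}\le x_r\le4\eta+6(2\eta)^k\le1/4 .
\end{equation}

\subsection{Propositions}

Throughout this subsection we fix a $\tau$-run from $\pi_0$. We assume that the invariant has held up to and including the current time, which lies in a round $r<2^k$. We consider one register, with local time $t$.

The first proposition shows that the clocks work as intended.

\begin{proposition}\label{prop:clocks}
\leavevmode
\begin{enumerate}[(a)]
\item If $t\le T$ and $S$ has an element at most $t$, then $e_S$ points at $\lambda'_s$ for the largest such element $s$. Otherwise $e_S$ points at some $\mu_j$.
\item The leader's hub has value $x_r$. The follower's hub has value $x_{r-1}$ at local times $0$ and $1$, and value $\val(\lambda'_t)\in[x_r-\zeta,x_r]$ at local times $2\le t\le T-1$.
\item For a schedule $S$, we have $\off(e_S)=0$ if $t\in S$, and $\off(e_S)\le-\kappa$ otherwise. The offset of $e_{S_0}$ is at least $\Delta-\zeta$ if $t=1$, is $0$ if $2\le t\le T-1$, and is at most $-\kappa$ otherwise.
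\item (I1) and (I2) hold at the next time.
\end{enumerate}
\end{proposition}

\begin{proof}
By (I1), the end of timer $s$ points at $\lambda'_s$ if $s-1\le t\le T$. Otherwise it points at $\mu_{J_s}$, and $J_s<2T$. Together with (I2), this gives (a).

Each $\mu_j$ and $\lambda_j$ has value $(1-P)v$, where by \eqref{eq:chain}
\[
\eta^{6b^2k}\le P\le\zeta\ \text{ for }\mu_j,\qquad \eta^{7b^3k+T}\le P\le\eta^{7b^2k}\ \text{ for }\lambda_j .
\]
A closed hub is in a holding period, and its guard is clean by (I3). So its value is the output, by \eqref{eq:close}. A following hub points at $\lambda'_t$. This gives (b).

Both hubs have value at least $\eta^{b+1}$. By \eqref{eq:chain}, the values therefore increase in steps of at least $\kappa$ along $\mu_1,\dots,\mu_{2T},h$ and along $\lambda'_1,\dots,\lambda'_{T-1}$. If $t\in\{T,T+1\}$, then
$\val(\lambda'_{T-1})\le x_{r-1}\le x_r-\Delta$, while $\val(\mu_1)\ge x_r-\zeta$. At all other local times, (b) gives $v'\ge(1-\eta^{7b^2k})v$, and hence
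\[
\val(\lambda'_1)-\val(\mu_{2T})\ge(\eta^{6b^2k}-2\eta^{7b^2k})\,v\ge\kappa .
\]
Thus, with all gaps at least $\kappa$,
\begin{align}
\lambda'_1\prec\dots\prec\lambda'_{T-1}\prec\mu_1\prec\dots\prec\mu_{2T}&\qquad\text{if }t\in\{T,T+1\},\label{eq:order1}\\
\mu_1\prec\dots\prec\mu_{2T}\prec\lambda'_1\prec\dots\prec\lambda'_{T-1}&\qquad\text{otherwise.}\label{eq:order2}
\end{align}
For (c), a clock that points at some $\mu_j$ has offset at most $-\kappa$. If it points at $\lambda'_s$, then $s\le t\le T$. For $2\le t\le T-1$ the hub points at $\lambda'_t$, so the offset is $0$ if $s=t$ and at most $-\kappa$ if $s<t$. For $t=T$ use \eqref{eq:order1}. The case $t=1$ occurs only for $S_0$, and the offset is then at least $x_r-\zeta-x_{r-1}$.

By Lemma~\ref{lem:lane}, the timers go to stage $0$ under \eqref{eq:order1} and advance under \eqref{eq:order2}. This preserves (I1).

For (I2), first let $t<T$. Then $e_{S,i-1}$ has the value of $\mu_{2T}$ or of some $\lambda'_s$ with $s<s(i)$. By \eqref{eq:order2}, the node $e_{S,i}$ next selects its timer exactly if the end of that timer points at $\lambda'_{s(i)}$, that is, if $s(i)\le t+1$. Now let $t\ge T$ and $i\le t-T+1$. Then $e_{S,i-1}$ has the value of $\mu_{2T}$. This exceeds the value of every timer end by at least $\kappa$, using \eqref{eq:order1} when $t=T$. So $e_{S,i}$ next selects $e_{S,i-1}$. For $t=2T-1$ this covers every $i$, as required at local time $0$.
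\end{proof}

Call $h$, $G$, $B$ and the clocks of the schedules the \emph{ports} of the register. A walk from $C$, or from a node of a gate, sensor, wire or the ladder, stays among such nodes until it hits a port. It does hit one, because the MDP is stopping. So the offset of its starting node is the expected offset of the first port that it hits. By Proposition~\ref{prop:clocks}(c), every port has offset at most $\ep$. We call the clock of a schedule $S$ \emph{low} if $t\notin S$.

\begin{proposition}\label{prop:gates}
\leavevmode
\begin{enumerate}[(a)]
\item A clean wire has offset $0$. A trigger with a dirty input, and any coin with a dirty wire as a successor, has offset at most $-\xi$.
\item A gate with schedule $S$ goes to stage $0$ if $t\in S$ and its input is clean. Otherwise it advances.
\item A sensor for $m_i$ with schedule $\{s\}$ is idle at the next time if $t\ne s$. Suppose that $t=s$ and that the ladder is set to $(c,0)$. Then the sensor is next active if $\phi_0(\pos(m_i))\ge v+\zeta$, and next idle if $\phi_0(\pos(m_i))\le v-\zeta$.
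\end{enumerate}
In particular, (I3) holds at the next time.
\end{proposition}

\begin{proof}
If the first port hit from a node is a low clock with probability at least $\eta^k$, then the offset of the node is at most
\begin{equation}\label{eq:low}
-\eta^k\kappa+\ep\le-\xi .
\end{equation}
Every gate has duration $1$, or has a singleton schedule and duration less than $2T$. So (I3) implies that the clock of every active gate or sensor is low. From a dirty wire there is therefore a path to a low clock through $O(\log k)$ coins, by Lemma~\ref{lem:size}. This path has probability at least $\eta^k$, even with two more coins in front. This proves (a).

For (b), suppose first that $t\notin S$ or that the input is dirty. Then $\off(\omega)\le-\xi$ by \eqref{eq:low}. By \eqref{eq:chain}, the values increase along $X_1,\dots,X_J,h$ in steps of at least $\eta^J\xi>\tau$, and Lemma~\ref{lem:lane}(a) applies. Now suppose that $t\in S$ and the input is clean. The gate is idle, since its clock is not low. The clock and the input both have offset $0$. Hence every exit has offset at least $\eta^{J+1}\off(G)\ge\eta^{J+1}\eta^N(1-v)>\tau$, by \eqref{eq:range}. Lemma~\ref{lem:lane}(c) applies.

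For (c), the sensor compares $h$ with $\coin(e_{\{s\}},m_i)$. If $t\ne s$, apply \eqref{eq:low} to this coin. If $t=s$, its offset is $p\cdot\off(m_i)$ with $p\ge\eta$. The claim follows from Lemma~\ref{lem:phi}(a), since $\eta^{N+1}\zeta>\tau$.
\end{proof}

Next we show that all selectors can be written in parallel, whatever their previous actions were, and that the last configuration written is then kept.

\begin{proposition}\label{prop:write}
\leavevmode
\begin{enumerate}[(a)]
\item Let $t=s+1$ with $s\in S^*$, and suppose that a configuration was commanded at local time $s$. Then the ladder is set to this configuration at local time $s+2$. If $s=T-3$, the hold gates of the unselected actions are then active.
\item If the current time and the next one lie in the same holding period, then (I5) holds at the next time.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Proposition~\ref{prop:gates}(b), the write gates that are now active are exactly those of the actions that were not prescribed. The same is true of the hold gates if $s=T-3$. If $s<T-3$, all hold gates are idle by (I3). All command wires are now clean by (I3), since $s+1\notin S^*$.

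Consequently, the first port hit from either successor of a selector is $h$, $G$, $B$, $e_{S^*}$, or, if $s=T-3$, the clock $e_{\{T-3\}}$. These clocks point at $\lambda'_s$. So they have a common offset $-E$ with $E\ge\kappa$, and none of the listed ports has a smaller offset.

A prescribed action enters its clean blocker with probability at least $1-\eta^{\ell/b}=1-\eta^4$. So its successor has offset at least $-\eta^4E$. The other action reaches $e_{S^*}$ through its blocker and its write gate with probability at least $\eta^3$. So its successor has offset at most $-\eta^3E+\ep$. The difference is at least $(\eta^3-\eta^4)\kappa-\ep>\tau$, and every selector takes the prescribed action. No write or hold gate fires at $s+1$. Hence the blockers of the prescribed actions stay clean, and active hold gates advance to stage $1$.

(b) From a selected action, the first port hit is $h$, $G$ or $B$, so its successor has offset at least $-\ep$. An unselected action has a dirty blocker, so its successor has offset at most $-\xi$. Hence no selector changes. No write or hold gate fires, since $t\notin S^*$. By (I3), the active hold gates are at stage $(t-T+2)\bmod2T\le T+3$, so they remain active.
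\end{proof}

\begin{proposition}\label{prop:hub}
(I4) holds at the next time.
\end{proposition}

\begin{proof}
The successor that the hub currently selects has offset $0$. If the hub is closed, Proposition~\ref{prop:clocks}(c) shows that it switches exactly when $t=1$.

Suppose that it follows. For $3\le t\le T-2$, a gate of the guard fired at local time $t-1$. So $\off(C)\le-\xi$, and the hub keeps following. For $t=2$ and $t=T-1$, the guard is clean and the register is in a holding period, so \eqref{eq:close} applies. At $t=2$ the output is $x_{r-1}$. Then $\off(C)\le-\eta^{N+1}(\Delta-\zeta)<-\tau$, and the hub keeps following. At $t=T-1$ the output is $x_{r+1}$. Then $\off(C)\ge\eta^{N+1}\Delta>\tau$, and the hub closes.
\end{proof}

The last proposition shows that the follower overtakes the leader, but only slightly.

\begin{proposition}\label{prop:progress}
If $t=T-2$, then (I5) and (I6) hold at the next time.
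\end{proposition}

\begin{proof}
The register is the follower of round $r$. Define $y^\pm$ by $\phi_0(y^\pm)=x_r\pm2\zeta$. These points exist, because $f\le x_{r-1}\le x_r-\Delta$ and $x_r\le1/4$.

By (I5), the controller reads at local time $2$ the leaf whose output is $x_{r-1}$. Let $y_0$ be the right endpoint of its interval. Lemma~\ref{lem:phi}(c) gives
\[
x_{r-1}-\eta^k\le\phi_0(y_0)\le x_{r-1},
\]
so $y_0<y^-$. The preceding propositions apply at every earlier time of the round. By Proposition~\ref{prop:gates}(b), the gates of the controller behave as designed. By Proposition~\ref{prop:write}(a), the ladder is set to the queried configuration at each local time $s_j+2$. At these times $v\in[x_r-\zeta,x_r]$, so by Proposition~\ref{prop:gates}(c) the answers satisfy \eqref{eq:answers}. Thus the controller runs the search on the splitting of Lemma~\ref{lem:split}, and commands the result $(\hat c,1)$ at $T-3$. Proposition~\ref{prop:write}(a) now gives (I5).

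We have $x_{r+1}=\phi_1(y_1)$, where $y_1=\max I_{\hat c}$ satisfies the bounds of Lemma~\ref{lem:search}. Let $D$ be the derivative of $\phi_0$ at $y^+$. By Lemma~\ref{lem:phi}(b),
\[
\phi_0(y_1)\le\phi_0(y^+)+D\cdot\big(\tfrac12(y^+-y_0)+(1-\beta)^n\big)
\le\phi_0(y^+)+\tfrac12\big(\phi_0(y^+)-\phi_0(y_0)\big)+\eta^k .
\]
Using $\phi_1\le\phi_0+\eta^k$ and (I6), we obtain
\[
x_{r+1}-x_r\le\tfrac12(x_r-x_{r-1})+3\zeta+\tfrac52\eta^k\le2^{-r}\eta+6\eta^k .
\]
In the other direction, $x_{r+1}\ge\phi_1(y^-)$, so Lemma~\ref{lem:phi}(c) gives
\[
x_{r+1}-x_r\ge\tfrac14\eta^{bk+\ell}(x_r-f-2\zeta)-2\zeta .
\]
If $r=0$, the follower is $R_1$, and $x_0-f_1\ge\eta^{b+1}$ by \eqref{eq:floors}. The right side is then at least $\eta^{2bk}\ge\Delta$, and $x_1\ge f_0+\eta^{2bk}$. If $r\ge1$, then $x_r-f\ge\eta^{2bk}$ by (I6), and the right side is at least $\eta^{4bk}=\Delta$. In both cases (I6) holds for $x_{r+1}$.
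\end{proof}

\subsection{Main theorem}

\begin{lemma}\label{lem:main}
Let $k$ be sufficiently large, and give the coins of the construction any probabilities in $[\eta,1-\eta]$. Then in every $\eta^{2N}$-run from $\pi_0$, the policy changes at least $2^k$ times.
\end{lemma}

\begin{proof}
The invariant holds at time $0$. Suppose that it holds up to a time $\nu<2^kT$. At time $\nu+1$, conditions (I1)--(I4) hold by Propositions~\ref{prop:clocks}, \ref{prop:gates} and~\ref{prop:hub}. Proposition~\ref{prop:write}(b) gives (I5) inside a holding period. Proposition~\ref{prop:progress} gives (I5) and (I6) at the start of one, and no new output is defined at other times. So the invariant holds up to time $2^kT$. By (I4), a hub changes its action in each of the $2^k$ rounds.
\end{proof}

\begin{theorem}\label{thm:reach}
For every $0\le\sigma<1/2$ there is $c_\sigma>0$ such that the following holds for all sufficiently large $N$. There are a stopping fair coin MDP with $N$ states and an initial policy such that, on every MDP within perturbation radius $\sigma$, Greedy PI takes at least $2^{c_\sigma N}$ iterations under the reachability criterion.
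\end{theorem}

\begin{proof}
Let $\eta=\min\{1/100,\,1/2-\sigma\}$, and make all coins of the construction fair. Every MDP within radius $\sigma$ is $\eta$-bounded, so Lemma~\ref{lem:main} applies to the run of Greedy PI. Take the largest $k$ for which the construction has at most $N$ states. By Lemma~\ref{lem:size}, $k=\Omega(N)$. Pad the MDP with coins that lead to the sinks.
\end{proof}

\section{Smoothed lower bounds for Greedy PI under the total, average and discounted reward criteria}\label{sec:rewards}

We replace the target by a gadget that collects an exponentially large reward, similar to the gadget $g_2$ of \cite{CY}. All other rewards then affect only the near-ties, which Lemma~\ref{lem:main} allows to be resolved arbitrarily.

\begin{theorem}\label{thm:rewards}
For every $0\le\sigma<1/2$ there is $c_\sigma>0$ such that the following holds for all sufficiently large $N$.
\begin{enumerate}[(a)]
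\item There are a stopping fair coin MDP with $N$ states and rewards in $\{0,1\}$, and an initial policy, such that on every MDP within perturbation radius $\sigma$, Greedy PI takes at least $2^{c_\sigma N}$ iterations under the total reward and the average reward criteria.
\item For every discount factor $\gamma<1$ above a threshold that depends only on $\sigma$, there are such an MDP and initial policy for which the corresponding bound under the discounted criterion is $\min\{2^N,1/(1-\gamma)\}^{c_\sigma}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eta=\min\{1/100,\,1/2-\sigma\}$. Take the construction of Section~\ref{sec:construction} with parameter $k$, and let $N_0$ be its number of states. Put $H=4bN_0$. Add coins $\Gamma_j=\coin(\Gamma_{j-1},\Gamma_H)$ for $1\le j\le H$, where $\Gamma_0=0^*$, and replace the sink $1^*$ by $\Gamma_H$. The new coins have reward $1$, and all other actions have reward $0$. The resulting MDP is stopping and has $N_1\le(4b+1)N_0$ states.

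Fix a perturbation. Under the average and discounted criteria, subtracting a constant from all rewards does not affect Greedy PI, so we subtract the perturbed reward of the loop at the sink. Under every criterion, the sink now yields nothing, the rewards of the $\Gamma_j$ lie in $[\eta,2]$, and all other rewards lie in $[-1,1]$. The average reward run is then the total reward run.

A walk from $\Gamma_H$ visits $\Gamma_H$ at least $\eta^{-H/b}$ times in expectation. So the total reward value $U$ of $\Gamma_H$, which does not depend on the policy, is at least $\eta^{1-4N_0}$. Under any policy, the expected time to reach $\{\Gamma_H,0^*\}$ from an original state is at most $N_0\eta^{-N_0}$. Hence an action of a decision node whose reachability appeal is $A$ has total reward appeal within $1+N_0\eta^{-N_0}$ of $UA$.

Now consider discounting. Let $\Lambda=N_1\eta^{-N_1}$, which bounds the expected time to reach the sink. Let $P$ be the transition matrix of a policy on the non-sink states, and let $V$ and $V_\gamma$ be its total and discounted value vectors. Then
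\[
V-V_\gamma=(1-\gamma)(I-\gamma P)^{-1}PV,
\]
so $\|V-V_\gamma\|_\infty\le2(1-\gamma)\Lambda^2$. The total and discounted appeals therefore differ by at most $4(1-\gamma)\Lambda^2$. This is at most $1$ if
\begin{equation}\label{eq:gamma}
1-\gamma\le\eta^{3N_1}.
\end{equation}

Suppose that the reachability appeals of two actions at a node differ by more than $\eta^{2N_0}$. Since
\[
U\eta^{2N_0}\ge\eta^{1-2N_0}>2\,(2+N_0\eta^{-N_0}),
\]
the two actions are ordered in the same way under the total reward criterion, and under the discounted criterion if \eqref{eq:gamma} holds. So the policies of Greedy PI from $\pi_0$ form an $\eta^{2N_0}$-run of the reachability MDP. By Lemma~\ref{lem:main}, there are at least $2^k$ iterations.

For (a), take the largest $k$ with $N_1\le N$. For (b), take the largest $k$ that also satisfies \eqref{eq:gamma}; then $k=\Omega(\min\{N,\log\frac1{1-\gamma}\})$. In both cases, pad the MDP to $N$ states.
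\end{proof}

In view of the upper bounds in \cite{Ye,HMZ,Scherrer}, part (b) is tight up to the constant $c_\sigma$ and a factor polynomial in $N$.

Theorems~\ref{thm:reach} and~\ref{thm:rewards} cover every random perturbation whose support has radius less than $1/2$. They also give bounds for noise that occasionally exceeds this radius.

\begin{corollary}\label{cor:random}
There is a constant $s_0>0$ with the following property. Take the MDPs of Theorem~\ref{thm:reach} or Theorem~\ref{thm:rewards}(a) for $\sigma=1/4$. Add independent centered Gaussian noise of standard deviation at most $s_0$ to each reward and to the bias of each coin, conditioning the biases to stay in $(0,1)$. Then the expected number of iterations of Greedy PI is $2^{\Omega(N)}$.
\end{corollary}

\begin{proof}
There are at most $3N$ parameters. If $s_0$ is small enough, each of them moves by at most $1/4$ with probability at least $2^{-c_\sigma/6}$. So with probability at least $2^{-c_\sigma N/2}$ there are at least $2^{c_\sigma N}$ iterations.
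\end{proof}

\section{A matching upper bound for robust constructions}\label{sec:upper}

We finally bound what any construction can achieve if it has to work for all perturbations within a given radius. The second half of the proof is the action elimination argument of \cite{Ye,HMZ,Scherrer}; see \cite{FH} for its total reward form. We include it for completeness.

\begin{theorem}\label{thm:upper}
Let $M$ be a stopping MDP with $N$ states and $m$ actions, under the total reward or the reachability criterion, and let $0<\sigma<1/2$. There is an MDP within perturbation radius $\sigma$ of $M$, with the same graph, on which Greedy PI takes at most $m(\Lambda\ln\Lambda+1)$ iterations from any initial policy, where $\Lambda=N\sigma^{-N}$. If $M$ is a fair coin MDP, one can take $\Lambda=N(\frac12+\sigma)^{-N}$.
\end{theorem}

\begin{proof}
The states can be listed, sinks first, so that every action of every state has a successor earlier in the list. Indeed, if the list could not be extended, each unlisted state would have an action that stays among the unlisted states, and $M$ would not be stopping. Replace the distribution $p$ of each action by $(1-\sigma)p$ plus mass $\sigma$ on one of its earlier successors. In a fair coin MDP, give the earlier successor of each coin probability $\frac12+\sigma$ instead. Under every policy, the expected time to reach a sink is now at most $\Lambda$.

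Let $\theta(s)\le\Lambda$ be the maximum of this expected time from $s$ over all policies. For every action $a$ at $s$,
\[
\sum_{s'}p(s'\mid s,a)\,\theta(s')\le\theta(s)-1\le(1-1/\Lambda)\,\theta(s).
\]
Let $\pi^*$ be an optimal policy with transition matrix $P^*$, and let $D^\pi=\val^{\pi^*}-\val^\pi$. Call $\val^{\pi^*}(s)-\appeal^{\pi^*}(s,a)\ge0$ the \emph{gap} of $a$. Then $D^\pi(s)$ is the expected sum of the gaps on the walk from $s$ under $\pi$.

Suppose that $\pi$ is not optimal, and let $a$ be its action of largest gap $d>0$. Then $D^\pi\le d\,\theta$. After an iteration, the value of every state is at least its greatest appeal before the iteration. Hence the next policy $\pi^+$ satisfies $D^{\pi^+}\le P^*D^\pi$. After any $j>\Lambda\ln\Lambda$ iterations, all entries of $D$ are therefore at most $(1-1/\Lambda)^jd\Lambda<d$, so $a$ is not selected. Thus some action is eliminated for good in every $\lfloor\Lambda\ln\Lambda\rfloor+1$ iterations.
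\end{proof}

For constant $\sigma$ the bound is $m\,2^{O(N)}$. For fair coin MDPs it forces $c_\sigma\le\log_2\frac{2}{1+2\sigma}$, and it is polynomial when $\frac12-\sigma=O(\frac{\log N}{N})$. In particular, no family of stopping coin MDPs is hard for Greedy PI for all biases in $(0,1)$ at once. For Simple PI, which switches one state at a time in a fixed order of priority, such a family does exist \cite{MC,CY}.

\section{Conclusion}

Perturbing the numerical data of an MDP while keeping its graph does not reduce the complexity of Greedy PI below exponential. With two actions per state, the number of iterations on the hardest instances is $2^{\Theta(N)}$ for every fixed radius below $1/2$, even for reachability.

Two questions remain. First, the constant $c_\sigma$ that we obtain is far below the limit set by Theorem~\ref{thm:upper}, and we do not know its true order as $\sigma\to1/2$. Second, our proof needs most of the noise to stay away from the extremes. Is the expected number of iterations still $2^{\Omega(N)}$, on a suitable graph, when the biases of the coins are independent and uniform on all of $(0,1)$?

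\end{document}
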